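# Paramodularity of a positive proportion of hypergeometric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at least half of the rational fibres of the mirror quintic are modular over ℚ: their L-functions are spin L-functions of weight 3 paramodular newforms that are not lifts. We prove the same for a positive proportion of the fibres of each of the fourteen hypergeometric families of Calabi–Yau type. More generally, we prove automorphy for a positive proportion of the rational fibres of every symplectic hypergeometric family of rank four with maximally unipotent monodromy at 0. The proof starts from a symmetric cube lift and propagates automorphy along a chain of congruences.

## 1. Introduction

### 1.1. The problem and earlier results

Let X/ℚ be a Calabi–Yau threefold whose third cohomology has Hodge numbers (1,1,1,1). It is conjectured that L(H³X,s) is the spin L-function of a weight 3 paramodular form whose level is the conductor [Gr, GvS]. The main case is the *typical* one, where the Galois image is Zariski dense in GSp₄. To my knowledge, the best previous results are the following.

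- **Cases that reduce to GL₂.** Rigid Calabi–Yau threefolds over ℚ are modular [GY]. So are certain threefolds whose H³ is induced from a real quadratic field [DPS, CSS] or is reducible [Du]. Roy [Ro] describes the paramodular newform attached to the symmetric cube of an elliptic curve.
- **Potential automorphy.** H³X becomes automorphic over some totally real field [PT]. This gives meromorphic continuation, but neither holomorphy nor a modular form over ℚ.
- **Residual modularity.** Tsuzuki and Yamauchi [TY] prove mod 2 automorphy of many mirror quintics over a real quadratic field, and propose to study the 2-adic question. Dummigan and Tornaría [DT] prove mod 5 paramodularity of one threefold.
- **Individual examples.** Faltings–Serre proofs for a few non-lift examples have been announced [DT, §1]. The candidates listed in [GvS] have levels 61, 94, 302 and 431.

I know of no previous proof of modularity for infinitely many typical threefolds, counted up to twist.

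### 1.2. New results

Put S = ℙ¹∖{0,1,∞}. For t ∈ S(ℚ), the mirror quintic X_t is the smooth toric Calabi–Yau compactification of

$$x_1+x_2+x_3+x_4+\frac{5^{-5}t}{x_1x_2x_3x_4}=1 .$$

The usual Dwork parameter ψ satisfies t = ψ⁻⁵.

Call a four-dimensional p-adic representation ρ of G_ℚ *paramodular* if there is a cuspidal paramodular newform f of weight 3, of level equal to the conductor M of ρ, such that L(ρ,s) = L(f,s,spin), including all bad Euler factors. In that case

$$\Lambda(s)=M^{s/2}\,\Gamma_{\mathbb C}(s)\,\Gamma_{\mathbb C}(s-1)\,L(\rho,s)$$

satisfies Λ(s) = ±Λ(4−s). For the representations below, Λ is the L-function of a cuspidal representation of GL₄, so it is entire.

**Theorem A.** *Let t ∈ ℚ have odd denominator, with t ∉ [0,1]. Suppose that the Galois group of*

$$g_t(x)=4x^5-5x^4+t$$

*contains A₅. Then H³(X_{t,ℚ̄}, ℚ₂) is typical and paramodular.*

Order rational numbers by height. The first two conditions are independent and have densities 2/3 and 3/4. The third fails only on a thin set, which has density 0. So Theorem A covers a set of t of density **1/2**.

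For example, it covers t = ψ = −1. Indeed, g₋₁ is irreducible modulo 3, and modulo 13 it is separable with exactly two roots. Its Galois group therefore contains a 5-cycle and a 3-cycle.

Now let γ = (a,b), with a,b nonzero elements of ℚ/ℤ. A *hypergeometric family of type γ* over a number field k is a lisse ℚ̄_p-sheaf 𝒱 of rank four on S_k, with a perfect alternating pairing into ℚ̄_p(−3), whose local monodromy

- is unipotent at 0,
- is a transvection at 1, and
- has eigenvalues e^{±2πia}, e^{±2πib} at ∞.

Section 3 constructs one of each type over a real cyclotomic field.

For a prime p, let p^e be the exact power of p dividing the order of a. Put

$$c_p(a)=\begin{cases}0&e=0,\\ e+\frac1{p-1}&e\ge1,\end{cases}\qquad \kappa_p(\gamma)=2c_p(a)+2c_p(b).$$

**Theorem B.** *Let 𝒱 be a hypergeometric family of type γ over a totally real abelian field k. Let N₀ be the order of γ, and fix a prime ℓ ≥ 7 not dividing N₀. For all t ∈ ℚ outside a thin set that satisfy*

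$$t\notin[0,1],\qquad v_5(t)\ge6,\qquad v_\ell(t)\ge5,\qquad v_p(t)>\kappa_p(\gamma)\ \text{ for all primes }p\mid 2N_0,\tag{1}$$

*the fibre 𝒱_t is typical and automorphic over k. If k = ℚ, it is paramodular.*

Fourteen types are defined over ℚ [DM]. They are the ten unordered pairs with a,b ∈ {1/2, 1/3, 1/4, 1/6}, together with (1/5,2/5), (1/8,3/8), (1/10,3/10) and (1/12,5/12). Each is realised by a family of motives over ℚ [BCM, RV]. The theorem also applies to H³ of any smooth projective family of threefolds over ℚ with one of these monodromy representations. For all fourteen types, κ₂ ≤ 16, κ₃ ≤ 6 and κ₅ ≤ 5. Taking ℓ = 7 gives the following.

**Corollary C.** *In each of the fourteen families, the fibre at*

$$t=2^{17}3^{7}5^{6}7^{5}\,m/n\notin[0,1],\qquad m,n\in\mathbb Z,\quad \gcd(n,210)=1,$$

*is typical and paramodular, apart from a thin set of t. In particular, a positive proportion of the rational fibres of each family is paramodular.*

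I do not prove modularity of the remaining fibres.

### 1.3. Method and credits

The idea taken from [Ro] is that symmetric cubes supply automorphic representations of Hodge type (1,1,1,1), and that Arthur's classification and local newform theory turn such representations into paramodular newforms of known level. Our motives are not symmetric cubes, but we connect them to symmetric cubes by congruences.

That the mirror quintic is a symmetric cube modulo 2, after a quadratic extension, is due to [TY]. Theorem A combines this with the 2-adic lifting theorem of Boxer–Calegari–Gee–Pilloni [BCGP] and a proof of ordinarity at 2.

For Theorem B we change γ one prime at a time. Darmon [Da] used such chains in rank two, assuming a lifting conjecture. The main difficulty is to prove ordinarity at primes dividing the order of γ, where the covers defining the motive are wildly ramified. Proposition 4.2 does this by finding a cohomology class on a Berkovich space. Ordinarity near a maximally unipotent point was studied for Dwork motives by Qian [Qi].

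Two dependencies should be noted. The lifting theorem (Q4) below is quoted from a preprint. The passage from GL₄ to Siegel forms uses Arthur's classification; see the introduction of [BCGP] for its status.

## 2. Conventions and quoted results

Fix isomorphisms ℚ̄_p ≅ ℂ for all p. Frobenius elements are geometric. The cyclotomic character ε has Hodge–Tate weight −1. A bar denotes semisimplified reduction.

Let F be totally real. Say that ρ: G_F → GSp₄(ℚ̄_p) is *of CY type* if it is almost everywhere unramified, has multiplier ε⁻³, and is de Rham with weights 0,1,2,3 at every embedding.

Such a ρ is *ordinary* if at each v | p it is upper triangular, with diagonal characters equal to 1, ε⁻¹, ε⁻², ε⁻³ on an open subgroup of inertia. It is *automorphic* if ρ ≅ r_p(Π) for a regular algebraic cuspidal representation Π of GL₄(𝔸_F). This Π is self-dual of weight 0, and local–global compatibility holds at all finite places [BLGGT, Theorem 2.1.1; Ca].

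We use ordinarity of Π in the sense of [BLGGT, §2.1]. A self-dual Π of weight 0 that is a twist of Steinberg at every v | p is ordinary.

**(Q1) Solvable descent** [BLGGT, Lemma 2.2.2]. Let F′/F be a solvable Galois extension, totally real or CM, over which ρ remains irreducible. Then ρ is automorphic if and only if its restriction to G_{F′} is.

**(Q2) Strict purity** [PT, Corollary 2.2]. Consider a weakly compatible system of semisimple representations of CY type, pure of weight 3. At every finite place v, its Frobenius-semisimple Weil–Deligne representation WD_v is pure of weight 3. It is independent of the coefficient prime p, including when v | p.

For p odd, a finite irreducible subgroup H ⊂ GL₄(𝔽̄_p) is *adequate* if H¹(H,𝔽̄_p) = H¹(H,ad⁰) = 0 and its semisimple elements span the matrix algebra [Th1, Definition 2.3 and Appendix].

**(Q3) Lifting for odd p** [Th1, Theorem 9.1; see also Th2, §7]. Let ρ be ordinary of CY type. Suppose that ρ̄ ≅ r̄_p(Π), where Π is cuspidal, ordinary and self-dual of weight 0. Suppose that for some CM quadratic extension E/F with ζ_p ∉ E, the group ρ̄(G_{E(ζ_p)}) is adequate. Then ρ is automorphic.

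Let P be the representation of S₅ on the sum-zero subspace of 𝔽̄₂⁵. Its restriction to A₅ ≅ SL₂(𝔽₄) is the Steinberg representation, the unique irreducible representation of dimension four.

**(Q4) Lifting for p = 2** [BCGP, Theorem 5.7.14]. Let ρ be 2-adic, ordinary and of CY type. Suppose that ρ̄ has image A₅ acting through P, and that every complex conjugation maps to a double transposition. Suppose that ρ̄ ≅ r̄₂(Π), where Π is cuspidal, ordinary and self-dual of weight 0. Then ρ is automorphic.

The cited lifting theorems are for unitary groups. The forms above follow by applying them over E and F(√−1), respectively, and using (Q1).

In (Q4), the image is the group A₅(b) to which [BCGP] apply their theorem. It is nearly adequate in their sense [BCGP, §8], and a 5-cycle is regular semisimple. Their strong residual oddness condition asks that the form ⟨x,cy⟩ not be alternating. This holds for c = (12)(34), since x = e₁+e₅ gives ⟨x,cx⟩ = 1.

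**(Q5) Topological cohomology** [Be, Theorem 1.1]. Let Z be a separated variety over a p-adic field, and let r ≠ p be prime. The natural map

$$H^i_c(|Z^{\rm an}_{\mathbb C_p}|,\overline{\mathbb Q}_r)\longrightarrow H^i_c(Z_{\overline{\mathbb Q}_p},\overline{\mathbb Q}_r)$$

is injective, and the local Galois group acts on its image through a finite quotient.

We also use Hilbert irreducibility, including its form for p-adic monodromy groups [Se1, §10.6]. A thin subset of a number field meets ℚ in a thin set [Se2, Proposition 3.2.1].

## 3. The hypergeometric systems

We need Levelt's lemma [BH, §3] in arbitrary characteristic.

**Lemma 3.1.** *Let A,B be invertible 4×4 matrices over an algebraically closed field. Suppose that their characteristic polynomials are coprime and that rank(A−B) ≤ 1. Then the pair acts irreducibly and is conjugate to the pair of companion matrices of these polynomials.*

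*Proof.* If W is an invariant subspace, then A = B either on W or on the quotient by W. Coprimality gives irreducibility.

Choose v ≠ 0 with (A−B)Aⁱv = 0 for i = 0,1,2. Then Aⁱv = Bⁱv for i ≤ 3. If these four vectors were dependent, they would span a proper invariant subspace. So they form the required basis. ∎

We apply this with B the monodromy at 0 and A the inverse of the monodromy at ∞. It shows that two hypergeometric families of the same type are geometrically isomorphic and geometrically irreducible. By Schur's lemma they differ by a character θ of the Galois group of the ground field. Comparing their pairings gives

$$\mathcal V'\cong\mathcal V\otimes\theta,\qquad\theta^2=1.\tag{2}$$

Fix N ≥ 3 with Nγ = 0. Put K = ℚ(μ_N), and let F be its maximal real subfield. Put (α₁,α₂,α₃,α₄) = (a,−a,b,−b).

Let U = (𝔾_m∖{1})⁴, with the map f = x₁x₂x₃x₄ to 𝔾_m. Let π: Y → U be the Galois cover with group G = μ_N² given by

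$$u^N=\frac{1-x_1}{1-x_2},\qquad w^N=\frac{1-x_3}{1-x_4}.$$

Let χ_γ be the character (ζ,ξ) ↦ ζ^{Na}ξ^{Nb} of G. The involution

$$s(x_1,x_2,x_3,x_4,u,w)=(x_2,x_1,x_4,x_3,u^{-1},w^{-1})$$

preserves f and inverts G. Complex conjugation also inverts G. Hence the twist of Y → U by s along K/F is a torsor Y′ → U′ over F under the *constant* group G.

Let 𝓛_γ be the rank one sheaf on U′ cut out by χ_γ, and put 𝓗_γ = R³f_!𝓛_γ. Its fibre at t is the χ_γ-part of H³_c(Y′_t).

**Proposition 3.2.**

1. *The restriction of 𝓗_γ to S_F is a hypergeometric family of type γ.*
2. *For t ∈ S(ℚ), its semisimplified fibres ρ_{γ,t,p} are of CY type. They form a weakly compatible system, pure of weight 3.*
3. *If γ and γ′ are types killed by N, and γ−γ′ has p-power order, then ρ̄_{γ,t,p} ≅ ρ̄_{γ′,t,p}.*

*Proof.* Over R = 𝒪_K[1/Np], the complex Rf_!𝓛_γ is the multiplicative !-convolution of four nontrivial Kummer sheaves in 1−x.

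Its cohomology sheaves are lisse on S_R and on the section t = 1. To see this, convolve one factor at a time. On either stratum, each step takes compactly supported cohomology of a sheaf on ℙ¹ that is lisse on a union of disjoint sections and on its complement. The sections are 0,1,t,∞ or 0,1,∞. Ramification along them is tame by Abhyankar's lemma, so the result is lisse (SGA 1, XIII).

In each positive characteristic, Katz's theorem [Ka, Theorem 8.4.2] gives the following facts:

- The complex is concentrated in degree 3, and agrees with the ∗-convolution.
- It is the middle extension to 𝔾_m of an irreducible rank four sheaf on S, pure of weight 3.
- The monodromy at 0 and ∞ has the stated eigenvalues, and the monodromy at 1 is a pseudoreflection.

Tame specialisation gives the same local monodromy in characteristic zero.

Define ⟨x,y⟩ = Tr(x ∪ s\*y), with values in ℚ̄_p(−3). This pairing is defined over F. It is alternating because the degree is odd and s² = 1. The agreement of the two convolutions and Poincaré duality make it perfect at a general point in positive characteristic. By lisseness it is perfect on all of S_R. The pseudoreflection is therefore a transvection. This proves (1).

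Perfectness also shows that H³_c(Y′_t) → H³(Y′_t) is an isomorphism on χ_γ-parts. So the fibre is a subquotient of H³ of a smooth G-equivariant compactification. In particular, it is de Rham, it is crystalline outside a fixed finite set of places, and its Hodge types are among (i,3−i) with 0 ≤ i ≤ 3.

By Lemma 3.1, the monodromy at 0 is a single Jordan block. By Schmid's theorem its logarithm has type (−1,−1) on the limit mixed Hodge structure. The logarithm commutes with G, and its cube is nonzero on the χ_γ-part. So all four Hodge numbers equal 1. This applies to every conjugate of χ_γ, which gives the Hodge–Tate weights.

Finally, at a good place v the trace formula gives

$$\det(1-T\,\mathrm{Frob}_v\mid\mathcal H_{\gamma,t})=\prod_{x}\bigl(1-\mathcal L_\gamma(\mathrm{Frob}_x)\,T^{\deg x}\bigr)^{-1},$$

where x runs over the closed points of the reduction of U′_t. The right side is independent of p, which completes (2). Under the hypothesis of (3), χ_γ and χ_{γ′} have the same reduction. So these polynomials are congruent, and Brauer–Nesbitt gives (3). ∎

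By (2) of the proposition, automorphy of ρ_{γ,t,p} is independent of p. When it holds, we say that (γ,t) is *automorphic*.

## 4. Ordinarity

Let v | p be a place with residue field of size q_v. The *slope* of a Frobenius eigenvalue λ on WD_v is v_p(λ)/v_p(q_v). Slopes are unchanged by finite extension of the local field. By (Q2), they can be computed using any coefficient prime.

**Lemma 4.1.** *If WD_v has slopes 0,1,2,3, then ρ_{γ,t,p} is ordinary at v.*

*Proof.* Let D be the associated filtered (φ,N)-module with descent data. Let D_i be its part of slope at most i. It is stable under Frobenius, monodromy and the descent data, and its normalised Newton number is 0+⋯+i.

At each embedding, the Hodge number of a submodule of rank i+1 is at least 0+⋯+i. Weak admissibility of D forces equality at every embedding. So D_i is weakly admissible with Hodge–Tate weights 0,…,i. The corresponding subrepresentations form the required flag. ∎

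The next proposition allows p to divide N.

**Proposition 4.2.** *Suppose that v_p(t) > κ_p(γ). Then at each v | p, the representation WD_v is a twist of the Steinberg parameter, with Frobenius eigenvalues ζ, ζq_v, ζq_v², ζq_v³ for a root of unity ζ. In particular, ρ_{γ,t,p} is ordinary.*

*Proof.* Take coefficients C = ℚ̄_r with r ≠ p, and write χ = χ_γ. It suffices to show that

$$H^3_c(|Y^{\rm an}_{t,\mathbb C_p}|,C)^{\chi}\ne0.\tag{3}$$

Indeed, (Q5) then gives a Frobenius eigenvalue on WD_v that is a root of unity. Since WD_v is pure of weight 3, the cube of its monodromy operator is nonzero. As its dimension is four, the assertion about WD_v follows. Lemma 4.1 then gives ordinarity.

Work over ℂ_p, with v(p) = 1. Let 𝓕 = (π_\*C)^χ, a sheaf on the topological space |U_t^an|. The left side of (3) is H³_c(|U_t^an|,𝓕).

Lift a,b, and hence the α_i, to rational numbers. The stalk 𝓕_x is nonzero exactly when χ is trivial on the decomposition group at x. Equivalently,

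$$\prod_{i=1}^4(1-x_i)^{N\alpha_i}\ \text{ is an $N$-th power in the completed residue field }\mathscr H(x).\tag{4}$$

The set of such x is open, because nearby decomposition groups are contained in the one at x.

*Step 1: a simplex over which 𝓕 is constant.* Put c_i = c_p(α_i). The binomial series for (1−x_i)^{α_i} converges when v(x_i) > c_i. By hypothesis,

$$\Delta=\{(d_i)\in\mathbb R^4:\ \textstyle\sum d_i=v(t),\ d_i>c_i\}$$

is a nonempty open 3-simplex.

The map x ↦ (v(x_i)) is proper on the analytic torus ∏x_i = t. It has a continuous section η given by monomial norms, whose image lies in U_t^an. Let D be the inverse image of Δ. It is open in U_t^an, and the binomial series trivialise 𝓕 on D.

*Step 2: 𝓕 vanishes on η(∂Δ).* By openness, it suffices to consider a rational point d in the interior of a facet. Thus d_i = c_i for one index i, and d_j > c_j for j ≠ i.

The factors in (4) with j ≠ i are N-th powers. So we must show that 1−x_i is not an n-th power in ℋ(η(d)), where n > 1 is the order of α_i. The residue field of ℋ(η(d)) is 𝔽̄_p(z,z′,z″), where z is the reduction of a constant multiple of x_i.

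If p ∤ n, then c_i = 0 and we may take z = x̄_i. The function 1−z is not an n-th power.

Suppose that p^e exactly divides n, with e ≥ 1. The binomial series y₁ = (1−x_i)^{1/p^{e−1}} converges at η(d). For m ≥ 1, its term of degree m has valuation at least

$$\frac{mp}{p-1}-v(m!)\ \ge\ \frac p{p-1}+m-1,$$

with equality for m = 1. Choose ϖ with ϖ^{p−1} = −p. Then y₁ = 1+ϖ^p z₁, where z₁ reduces to a nonzero constant multiple of z.

If 1−x_i were a p^e-th power, then y₁ would be a p-th power, say y₁ = (1+ϖh)^p. Expanding shows that h is integral and that

$$\bar h^{\,p}-\bar h=\bar z_1 .$$

This is impossible, because the right side has a simple pole along z = ∞.

*Step 3: a nonzero class.* By Steps 1 and 2, the restriction of 𝓕 to the compact set η(Δ̄) is the constant sheaf on Δ extended by zero. Pullback, extension by zero and restriction give maps

$$H^3_c(\Delta,C)\to H^3_c(D,\mathcal F)\to H^3_c(|U_t^{\rm an}|,\mathcal F)\to H^3(\eta(\bar\Delta),\mathcal F)=H^3_c(\Delta,C).$$

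Their composite is the identity. Since H³_c(Δ,C) = C, this proves (3). ∎

**Proposition 4.3.** *Let γ = (1/5,2/5) and N = 5. If t ∈ S(ℚ) has odd denominator, then ρ_{γ,t,2} is ordinary.*

*Proof.* If v₂(t) > 0, apply Proposition 4.2. Otherwise m = v₂(t−1) is positive. Work at the place of K = ℚ(μ₅) above 2, whose residue field has size q = 16, and use 3-adic coefficients.

By Abhyankar's lemma, inertia acts on 𝓗_{γ,t} through the m-th power of the local monodromy at 1. Its monodromy operator is therefore a nonzero multiple of x ↦ ⟨x,δ⟩δ for some δ ≠ 0. Frobenius conjugates this operator to q⁻¹ times itself, and scales the pairing by q³. Hence its eigenvalue λ on δ satisfies λ² = q². The slopes 1 and, by duality, 2 occur.

Again by tameness, the inertia invariants are the stalk at 1 of the middle extension in characteristic 2. By Katz's theorem, this stalk is H³_c of U₁ over 𝔽̄₂ with coefficients in 𝓛_γ. Its Frobenius eigenvalues are algebraic integers, with sum

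$$-\sum_{x\in U_1(\mathbb F_{16})}\ \prod_{i=1}^4\chi_i(1-x_i),$$

where the χ_i are the four characters of order 5 of 𝔽₁₆^×.

Modulo the maximal ideal of ℤ̄₂, these characters become y ↦ y³, y⁶, y⁹, y¹². Expand the product and sum over the group ∏x_i = 1. Only the monomials (x₁x₂x₃x₄)^j survive. So the trace reduces to

$$\sum_{j=0}^3\binom3j\binom6j\binom9j\binom{12}j\equiv1\pmod2,$$

because 12, 66 and 220 are even. Thus slope 0 occurs, and by duality so does slope 3. Apply Lemma 4.1. ∎

## 5. Moving between types at an odd prime

**Lemma 5.1.** *Let p be odd, and suppose that the prime-to-p part (a′,b′) of γ has both coordinates nonzero. Then the geometric monodromy group Γ of 𝓗_γ modulo p is conjugate to Sp₄(𝔽_q) for a power q of p. Multiplication by q preserves {±a′,±b′}.*

*Proof.* Reduce a stable lattice. The generators A,B still have coprime characteristic polynomials, so Lemma 3.1 applies. The reduction is irreducible and self-dual, and T = A⁻¹B is a transvection.

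Let Γ₀ be the normal closure of T. The quotient Γ/Γ₀ is generated by the unipotent element B, so it is a p-group. It permutes the Γ₀-isotypic components transitively. Their number divides 4, so there is only one. Since T−1 has rank one, this component has multiplicity one. Thus Γ₀ is irreducible.

In odd characteristic and dimension four, a finite irreducible group generated by transvections is conjugate to a special linear, special unitary or symplectic group over a finite field [ZS]. Self-duality forces Γ₀ = Sp₄(𝔽_q).

Its normaliser is 𝔽̄_p^×·GSp₄(𝔽_q), whose quotient by Γ₀ has no element of order p. Hence Γ = Γ₀. The last assertion holds because the eigenvalues of A are stable under x ↦ x^q. ∎

The next lemma uses the method of Cline–Parshall–Scott [CPS].

**Lemma 5.2.** *Let q be a power of an odd prime p, with q ∉ {3,5,9}. Every finite group H with Sp₄(𝔽_q) ⊂ H ⊂ 𝔽̄_p^×·GSp₄(𝔽_q) is adequate.*

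*Proof.* The group Γ = Sp₄(𝔽_q) is perfect and has index prime to p in H. So it suffices to prove the spanning condition for Γ, and that H¹(Γ,M) = 0 for M = M₄(𝔽̄_p).

The torus T = {diag(x,y,y⁻¹,x⁻¹)} acts through four distinct characters, so it spans the diagonal matrices. By conjugation and Witt's theorem, the span of the semisimple elements contains every map z ↦ ⟨z,w⟩v with v,w ∈ 𝔽_q⁴ and ⟨v,w⟩ = 1. These maps span M.

Let J be the upper unipotent subgroup of Γ. Restriction embeds H¹(Γ,M) in Z¹(J,M)^T/B¹(J,M)^T. We have

$$\dim B^1(J,M)^T=\dim M^T-\dim M^{TJ}=4-1=3.$$

The abelianisation of J is the product of the two simple root groups, on which T acts by x/y and y². Filter M by a TJ-stable flag. By left exactness of Z¹, the dimension of Z¹(J,M)^T is at most the total multiplicity in M of the characters

$$(x/y)^{p^j},\qquad y^{2p^j}\qquad(1\le p^j<q).$$

The nontrivial weights of M are x^{±1}y^{±1}, each twice, and x^{±2}, y^{±2}, each once. No character in the display is trivial. A match requires q−1 to divide p^j±1 in the first case, or 2(p^j±1) in the second.

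For q ∉ {3,5,9} we have 2(p^j+1) < q−1. So the only matches have j = 0 and are with x/y and y² themselves. The bound is 2+1 = 3, and H¹(Γ,M) = 0. ∎

**Proposition 5.3.** *Let p be odd, and let γ,γ′ be types killed by N whose difference has p-power order. Suppose that Lemma 5.1 applies to γ, with q ∉ {3,5,9}. For t ∈ S(ℚ) outside a thin set, with*

$$v_p(t)>\max(\kappa_p(\gamma),\kappa_p(\gamma')),$$

*automorphy of (γ,t) implies automorphy of (γ′,t).*

*Proof.* The arithmetic monodromy group modulo p normalises Sp₄(𝔽_q). Outside a thin set, it equals the image of ρ̄_{γ,t,p}. Since Sp₄(𝔽_q) is perfect, the image still contains it over any solvable extension of F. By Lemma 5.2, the image is adequate over every such extension.

Let Π be the automorphic representation attached to (γ,t). By Proposition 4.2 it is a twist of Steinberg at every v | p, so it is ordinary. By the same proposition, ρ_{γ′,t,p} is ordinary. The two reductions agree by Proposition 3.2(3). Apply (Q3) with any CM quadratic extension E/F not containing ζ_p. ∎

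## 6. The symmetric cube

**Proposition 6.1.** *Suppose that γ−(1/5,2/5) has 2-power order. Let t ∈ ℚ∖[0,1]. Suppose that the Galois group of g_t contains A₅ and that ρ_{γ,t,2} is ordinary. Then (γ,t) is automorphic.*

*Proof.* **The residual representation.** The cover x ↦ 5x⁴−4x⁵ is étale over S. Its local monodromies at 0, 1 and ∞ are a 4-cycle, a transposition and a 5-cycle. On P they act as a unipotent element, a transvection, and an element whose eigenvalues are the primitive fifth roots of unity.

By Lemma 3.1, the resulting sheaf is geometrically isomorphic to 𝓗_γ modulo 2. The two sheaves therefore differ by a character θ: G_F → 𝔽̄₂^×. Both determinants are trivial, so θ⁴ = 1, and hence θ = 1. Thus ρ̄_{γ,t,2} is P composed with the action on the roots of g_t. For the mirror quintic, this recovers a theorem of [TY].

Since t ∉ [0,1], the polynomial g_t has exactly one real root. So complex conjugation is a double transposition, and L = F(√disc g_t) is totally real. The image of G_L is A₅. This remains true after any solvable extension.

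**An automorphic lift.** We follow [TY] and [BCGP, §8]. Embed A₅ in PGL₂(ℂ). By Tate's theorem, the resulting projective representation lifts to an Artin representation τ: G_L → GL₂(ℂ). It is totally odd, because complex conjugation is projectively nontrivial. Enlarge L by a solvable totally real extension so that τ is unramified above 2.

By the odd Artin conjecture over totally real fields [PS], τ comes from a Hilbert cusp form of weight one. Its Satake parameters above 2 are roots of unity, so it is ordinary. It therefore lies in a Hida family [Wi, Theorem 3]. A specialisation in parallel weight 2 gives an ordinary cuspidal representation σ with r̄₂(σ) ≅ τ̄.

The character ε·det r₂(σ) has finite order and is totally even. After a further cyclic totally real extension, we may assume that it is trivial. Then τ̄ has image SL₂(𝔽₄), up to conjugacy. In characteristic 2, the symmetric cube of the standard representation is its tensor product with its Frobenius twist. This is the Steinberg representation, so

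$$\mathrm{Sym}^3\bar\tau\cong\bar\rho_{\gamma,t,2}|_{G_L}.$$

By Kim–Shahidi [KS], Π = Sym³σ is automorphic. It is cuspidal, since σ has weight 2 and is not dihedral. It is self-dual of weight 0.

It is also ordinary. At v | 2, the representation σ_v is a subquotient of a principal series whose characters χ₁,χ₂ have the ordinary valuations. Then Π_v is a subquotient of the principal series with characters χ₁ⁱχ₂^{3−i}, which again have the ordinary valuations.

Now (Q4) gives automorphy over L. Repeated use of (Q1) descends it to F. ∎

## 7. Proofs of the theorems

**Lemma 7.1.** *An automorphic representation ρ of G_ℚ of CY type is paramodular.*

*Proof.* We use the argument of [Ro, §§1.1–1.2]. Let Π be the corresponding self-dual cuspidal representation of GL₄.

Its archimedean parameter is the sum of the representations of the real Weil group induced from (z/z̄)^{1/2} and (z/z̄)^{3/2}. These are inequivalent, irreducible and symplectic, so their sum is not orthogonal. By [A, Theorem 1.4.2], Π is of symplectic type.

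Thus Π is a simple generic parameter for SO₅ ≅ PGSp₄. Every member of its global packet is cuspidal automorphic [A, Theorem 1.5.2; Sc]. Choose the generic member at each finite place, and the holomorphic discrete series of weight 3 at infinity.

Each finite component has a paramodular newvector, unique up to scalar, at the level of its conductor [RS, Theorem 7.5.4 and Corollary 7.5.5]. These vectors give the required newform. Local–global compatibility identifies its level and all its Euler factors with those of ρ. ∎

### Proof of Theorem A

Take γ = (1/5,2/5) and N = 5, so that F = ℚ(√5). Propositions 4.3 and 6.1 show that (γ,t) is automorphic.

The Picard–Fuchs equation of the mirror quintic is that of ₄F₃(1/5,2/5,3/5,4/5;1,1,1;t). So its third cohomology is a hypergeometric family of type γ over ℚ. Let ρ be the representation on H³(X_{t,ℚ̄},ℚ₂).

By (2), the restriction of ρ to G_F is a twist of ρ_{γ,t,2} by a character of order at most 2. Its reduction has image containing A₅ acting through P. In particular, ρ stays absolutely irreducible over every solvable extension. By (Q1) and Lemma 7.1, it is paramodular.

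It remains to show that ρ is typical. Let 𝐆 be the Zariski closure of its image. The Hodge–Tate weights are distinct, so by Sen's theorem the restriction to 𝐆° is multiplicity free. If this restriction were reducible, ρ would be induced from a field of degree 2 or 4. It would then be reducible over a solvable extension, which is impossible.

So the derived group of 𝐆° is an irreducible connected subgroup of Sp₄. It is therefore Sp₄ or Sym³SL₂. In the second case, the projective image of ρ would be a compact subgroup of the ℚ₂-points of a form of PGL₂. Such groups are prosolvable, which contradicts the presence of A₅. Hence 𝐆 contains Sp₄. Since the multiplier has infinite order, 𝐆 = GSp₄. ∎

### Proof of Theorem B

Choose N divisible by 10ℓN₀ such that k is contained in F = ℚ(μ_N)⁺. Write γ_p for the p-primary component of γ. We pass to γ through finitely many types, discarding a thin set of t at each step.

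**Step 1.** Put

$$\gamma^{(0)}=\gamma_2+(1/5,\,2/5).$$

We have κ₂(γ⁽⁰⁾) = κ₂(γ), so Proposition 4.2 gives ordinarity at 2. Outside a thin set, g_t has Galois group S₅. By Proposition 6.1, (γ⁽⁰⁾,t) is automorphic.

**Step 2.** Put

$$\gamma^{(1)}=\gamma^{(0)}+(1/\ell,\,1/\ell).$$

Apply Proposition 5.3 at ℓ. The prime-to-ℓ part is γ⁽⁰⁾, whose coordinates are nonzero. The number q is a power of ℓ ≥ 7, so it is not 3, 5 or 9. The two values of κ_ℓ are 0 and 4ℓ/(ℓ−1), both less than 5. Hence (γ⁽¹⁾,t) is automorphic.

**Step 3.** For each odd prime p dividing 5N₀ in turn, replace the p-primary component of the current type by γ_p. We check the hypotheses of Proposition 5.3 at p.

The ℓ-primary component is always (1/ℓ,1/ℓ). So both coordinates of the prime-to-p part are nonzero. Lemma 5.1 gives q ≡ ±1 (mod ℓ), which excludes q = 3, 5 and 9.

The old value of κ_p is 5 if p = 5, and 0 otherwise. The new value is κ_p(γ). Both are less than v_p(t) by (1).

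After these replacements, (γ+(1/ℓ,1/ℓ), t) is automorphic.

**Step 4.** Apply Proposition 5.3 at ℓ once more, to remove the ℓ-primary component. The prime-to-ℓ part is now γ, whose coordinates are nonzero. The other hypotheses hold as in Step 2. Thus (γ,t) is automorphic.

**Step 5.** The identity component of the Zariski closure of the geometric monodromy of 𝒱 is reductive, and it contains a regular unipotent element and a transvection. The first makes it irreducible, and the second excludes Sym³SL₂. So it is Sp₄. By p-adic Hilbert irreducibility, 𝒱_t is typical outside a further thin set. It then stays irreducible over F.

By (2) and Step 4, the restriction of 𝒱_t to G_F is automorphic. Since F/k is abelian, (Q1) gives automorphy over k. If k = ℚ, Lemma 7.1 gives paramodularity. ∎

**Remark.** Each family over ℚ yields infinitely many newforms up to twist. For every large prime r, the theorems cover some t ≡ 1 (mod r), because a thin set has density zero. Inertia at r then acts through nontrivial transvections, so r divides the conductor of every twist.
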